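# A 1.655-approximation for multistage and submodular prize-collecting Steiner tree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bampis, Escoffier and Kononov gave a 3.53-approximation for multistage prize-collecting Steiner tree. We give a deterministic polynomial-time 1.655-approximation, which works for any nonnegative submodular penalty function. This improves the factor 2 known for monotone submodular penalties. It also improves the factor 1.7994 known for the ordinary, single-stage prize-collecting Steiner tree problem.

## 1. Problems and results

**Submodular prize-collecting Steiner tree.** The input consists of:

- a connected graph on a vertex set $V$, with nonnegative rational edge costs;
- a root $r$ and a set of clients $N\subseteq V\setminus\{r\}$;
- a value oracle for a submodular function $g:2^N\to\mathbb Q_{\ge0}$, not necessarily monotone.

A solution is a served set $U\subseteq N$ and a tree containing $U\cup\{r\}$. Its value is the cost of the tree plus $g(N\setminus U)$. Ordinary prize-collecting Steiner tree (PCST) is the case of additive $g$.

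**Multistage PCST** [4]. There are stages $t=1,\dots,\tau$ on a common vertex set, each with its own edge costs and penalties $\pi^t_v\ge0$. In each stage we choose a served set and a tree connecting it to $r$. We pay for the trees and for the penalties of unserved vertices. We also pay $\lambda_v^t\ge0$ whenever $v$ is served in exactly one of the stages $t,t+1$. As in the integer program and the algorithm of [4], a tree may pass through an unserved vertex.

### Previous results

- **Multistage PCST.** The ratio proved in [4] is 3.53.
- **Monotone submodular penalties.** Sharma, Swamy and Williamson [15] obtained 2.54, and Ahmadi, Gholami, Hajiaghayi, Jabbarzade and Mahdavi [2] obtained 2. Both results hold in a more general forest model. With the simple reductions given below, [2] also yields ratio 2 for multistage PCST.
- **Ordinary PCST.** Goemans and Williamson [11] obtained 2, Archer, Bateni, Hajiaghayi and Karloff [3] obtained 1.9672, and Ahmadi et al. [1] obtained 1.7994.

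To my knowledge, 2 and 1.7994 are the best previous bounds.

### New results

Put
$$p=\ln4,\qquad \gamma^*=4e^{-2}(4/9)^{p-1}=0.395753\ldots,\qquad \rho^*=\frac1{1-\gamma^*}=1.65495\ldots$$

**Theorem 1.** For every fixed $\rho>\rho^*$, and in particular for $\rho=1.655$, submodular PCST has a deterministic polynomial-time $\rho$-approximation algorithm.

**Corollary 2.** Ordinary PCST and multistage PCST, with the number of stages part of the input, have deterministic polynomial-time 1.655-approximation algorithms.

*Proof.* Take disjoint copies of the stage graphs and identify their roots. The clients are the pairs $(v,t)$ with $v\ne r$. For a set $S$ of unserved clients, let
$$g(S)=\sum_{(v,t)\in S}\pi_v^t+\sum_v\sum_{t<\tau}\lambda_v^t\,\bigl|\mathbf 1_S(v,t)-\mathbf 1_S(v,t+1)\bigr|.$$
This is an additive function plus a cut function, so it is nonnegative and submodular. A tree containing the common root is exactly a union of one rooted tree per stage. Apply Theorem 1. ∎

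The linear program used in [4] has integrality gap 2 already for one stage, so this guarantee cannot hold relative to it.

Section 6 also lowers the ratio 3.034 of [4] for multistage prize-collecting TSP to 2.056. That improvement needs only standard threshold rounding. It does not reach the single-stage ratios 1.599 [6] and 1.55576 [13].

### Approach and credit

We round a fractional service vector $y$ at a threshold $\theta$, following Bienstock et al. [5], and average over $\theta$, following Goemans (see [9]). We connect each threshold set by the local search of Traub and Zenklusen [17], which builds on the witness trees of [8] and the potential of [10].

The usual scaling argument charges $p/\theta$ at threshold $\theta$, which would give a ratio of only about 1.946. The main new ingredient is Lemma 6. It shows that the loss from approximating Steiner trees and the loss from rounding $y$ cannot both be large. We use it to turn the local optima into linear prices that nearly lower-bound the cost of every Steiner tree. These prices drive a gradient search for a good $y$.

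The analysis also uses the shifting idea of Borchers and Du [7]. Its accounting for prunable edges of the optimum is related to the distinction between single-edge and multi-edge moats in [1]. Apart from elementary facts about submodular functions, the only external result needed for Theorem 1 is that a submodular function given by a value oracle can be minimized in polynomial time [14]. The running time is polynomial for fixed $\rho$, with a very large exponent.

## 2. From prices to an approximation algorithm

We work in the shortest-path metric $d$ on $V$, where zero distances are allowed. A connected set of metric edges can be converted into a tree of the original graph at no extra cost.

Let $\operatorname{St}(U)$ be the minimum cost of a tree containing $U\cup\{r\}$. For a vector $x$, write $x(S)=\sum_{v\in S}x_v$. Let $n=|N|$. For $y\in[0,1]^N$, let
$$N_\theta=\{v\in N:y_v\ge\theta\}.$$

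Throughout, fix a rational $\gamma\in[\gamma^*,1/2]$ and an $\varepsilon>0$ such that $1/\varepsilon$ is an integer.

**Theorem 3 (prices).** Suppose that $\Delta>0$ and $d(r,v)\le\Delta$ for all $v\in N$. Given a rational $y\in[0,1]^N$, one can compute in polynomial time

- trees $T_\theta$ containing $N_\theta\cup\{r\}$ for $\theta\in[\gamma,1]$, one for each distinct set $N_\theta$, and
- a rational vector $\xi\in[0,n\Delta]^N$,

such that
$$\int_\gamma^1 d(T_\theta)\,d\theta\le \xi\cdot y \tag{1}$$
and
$$\xi(U)\le(1+\varepsilon)\operatorname{St}(U)+\varepsilon\Delta\qquad\text{for every }U\subseteq N. \tag{2}$$

Theorem 3 is proved in Sections 3–5.

### Proof of Theorem 1 from Theorem 3

**Step 1: make the penalty monotone.** Replace $g$ by
$$\bar g(S)=\min_{S\subseteq S'\subseteq N}g(S').$$
This function is nonnegative and monotone, and it can be evaluated by submodular minimization. It is submodular: apply submodularity of $g$ to the minimizers for two given sets.

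We have $\bar g\le g$. Conversely, a solution for $\bar g$ gives a solution of the same value for $g$, by keeping the tree and serving only $N\setminus S'$ for the minimizer $S'$. So we may assume that $g$ is monotone.

**Step 2: bound the numbers.** Let $U^*$ be an optimal served set. By trying all possibilities, we may assume that we know
$$\Delta=\max_{v\in U^*\cup\{r\}}d(r,v)\le\operatorname{St}(U^*).$$
Let $N'=\{v\in N:d(r,v)\le\Delta\}$, which contains $U^*$. If $\Delta=0$, then serving $N'$ is optimal. Otherwise put $g_0=g(N\setminus N')$ and
$$f(S)=\min\bigl\{|N'|\Delta,\ g(S\cup(N\setminus N'))-g_0\bigr\}\qquad(S\subseteq N').$$
Truncating a monotone submodular function preserves both properties. Hence $f$ is monotone and submodular, with $f(\emptyset)=0$. Also,
$$\operatorname{St}(U^*)+f(N'\setminus U^*)+g_0\le\mathrm{OPT}.$$

A solution of value $z$ for $(N',f)$ gives one of value at most $z+g_0$ for $(N,g)$. If the truncation is inactive, use the same solution. If it is active, then $z\ge|N'|\Delta$, and we serve all of $N'$ by a star instead.

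Rename $N'$ as $N$, and let $n=|N|$. We will find a solution whose value $z$ for $f$ satisfies
$$(1-\gamma)z\le(1+4\varepsilon)\operatorname{St}(U^*)+f(N\setminus U^*). \tag{3}$$
Since $g_0\ge0$, this gives ratio $(1+4\varepsilon)/(1-\gamma)$, which can be made arbitrarily close to $\rho^*$. For $\gamma=0.39576$ and $\varepsilon=10^{-6}$, it is below 1.655.

Scale costs and penalties so that $\Delta=1$. Let $y^*$ be the indicator vector of $U^*$.

**Step 3: one iteration.** Given $y$, apply Theorem 3. Let $z(y)$ be the best value among the solutions $(N_\theta,T_\theta)$.

Order the clients $v_1,\dots,v_n$ by nondecreasing $y$, and form Edmonds' greedy vector
$$\psi_{v_i}=f(\{v_1,\dots,v_i\})-f(\{v_1,\dots,v_{i-1}\})\in[0,n].$$
Submodularity gives $\psi(S)\le f(S)$ for every $S$. Equality holds for initial segments of the order, and these include all the sets $N\setminus N_\theta$. Therefore
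$$\int_\gamma^1 f(N\setminus N_\theta)\,d\theta\le\int_0^1\psi(N\setminus N_\theta)\,d\theta=\psi\cdot(\mathbf 1-y).$$
Put $q=\xi-\psi\in[-n,n]^N$. By (1) and (2),
$$\begin{aligned}
(1-\gamma)z(y)&\le\xi\cdot y+\psi\cdot(\mathbf 1-y)\\
&=\xi(U^*)+\psi(N\setminus U^*)+q\cdot(y-y^*)\\
&\le(1+\varepsilon)\operatorname{St}(U^*)+f(N\setminus U^*)+\varepsilon+q\cdot(y-y^*).
\end{aligned}$$
Since $\operatorname{St}(U^*)\ge1$, the value $z(y)$ satisfies (3) whenever $q\cdot(y-y^*)\le2\varepsilon$.

**Step 4: gradient search.** Start from $y=0$. In each iteration, carry out Step 3 and round every coordinate of $q$ toward zero to a multiple of $\varepsilon/n$. Call the result $\tilde q$. With $\sigma=\varepsilon/n^3$, the next iterate $y'$ is $y-\sigma\tilde q$, clipped coordinatewise to $[0,1]$.

If $q\cdot(y-y^*)>2\varepsilon$, then $\tilde q\cdot(y-y^*)>\varepsilon$. Clipping does not increase the distance to $y^*$, and $\|\tilde q\|^2\le n^3$. Hence
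$$\|y'-y^*\|^2\le\|y-y^*\|^2-2\sigma\varepsilon+\sigma^2n^3=\|y-y^*\|^2-\varepsilon^2/n^3.$$
Initially $\|y-y^*\|^2\le n$. So one of the first $n^4/\varepsilon^2+1$ iterations yields a solution satisfying (3), and we return the best solution seen. All coordinates of all iterates are multiples of $\varepsilon^2/n^4$, so their bit sizes stay polynomial. ∎

## 3. Local search and cost shares

Set $k=4/\varepsilon$ and $\delta=\varepsilon\Delta/n$. Let $H(m)=\sum_{i=1}^m1/i$, with $H(0)=0$. Fix a terminal set $L$ with $r\in L\subseteq N\cup\{r\}$. This section presents a version of the local search of [17] and proves the properties we need.

A **network on** a nonempty set $X\subseteq V$ consists of

- a tree $W$ with vertex set $X$, whose edges are called *witnesses*;
- a multiset $F$ of metric edges on $V$, with loops allowed;
- a nonempty set $W_e\subseteq W$ of witnesses for each $e\in F$.

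For every witness $w=uv$, the edges $\{e\in F:w\in W_e\}$ must connect $u$ and $v$. In particular, $F$ connects $X$. Define the potential of the network and the weight of a witness by
$$\Phi=\sum_{e\in F}d(e)H(|W_e|),\qquad \omega(w)=\sum_{e:\,w\in W_e}\frac{d(e)}{|W_e|}.$$
Then $\omega(W)=d(F)\le\Phi$.

A network is **small** if $|X|\le2^k$ and $|F|\le2^{k+2}$. For fixed $k$, all small networks can be enumerated in polynomial time.

Now consider a network on $L$. For $t\ge0$, let $W^{\le t}$ be the forest on $L$ formed by the witnesses of weight at most $t$. For nonempty $X\subseteq L$, let $\kappa_t(X)$ be the number of components of $W^{\le t}$ that meet $X$. Define
$$M(X)=\int_0^\infty(\kappa_t(X)-1)\,dt.$$
Counting components gives
$$M(X\cup X')\le M(X)+M(X')\qquad\text{if }X\cap X'\ne\emptyset. \tag{4}$$

**Lemma 4.** One can compute $D\subseteq W$ such that $\omega(D)=M(X)$ and each component of $W-D$ contains exactly one vertex of $X$. In particular, $M(L)=d(F)$.

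*Proof.* Insert the witnesses in order of nondecreasing weight, as in Kruskal's algorithm. Put a witness in $D$ if both components that it joins meet $X$.

By induction, a current component that misses $X$ contains no edge of $D$. Also by induction, $D$ splits a current component that meets $X$ into pieces containing exactly one vertex of $X$ each.

The number of components meeting $X$ drops by one exactly when a witness enters $D$. Thus $D$ has $\kappa_t(X)-1$ witnesses of weight greater than $t$. Integrating over $t$ gives $\omega(D)=M(X)$. For $X=L$ we have $D=W$. ∎

**Lemma 5.** In polynomial time one can compute a network on $L$ with $d(F)\le n\Delta$ such that
$$M(X)\le\Phi(\mathcal G)+\delta \tag{5}$$
for every small network $\mathcal G$ on a set $X\subseteq L$.

*Proof.* Start with the star centered at $r$, each edge being its own witness. Its potential is at most $n\Delta$.

Suppose some $\mathcal G$ violates (5). Take $D$ from Lemma 4 and delete it from $W$ and from every $W_e$. Discard the edges of $F$ whose witness sets become empty. Then add $\mathcal G$, using new copies of its edges and witnesses. By Lemma 4, the witnesses again form a spanning tree of $L$, so the result is a network on $L$.

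An edge $e$ that loses $j$ of its $m$ witnesses lowers the potential by
$$d(e)\bigl(H(m)-H(m-j)\bigr)\ge d(e)j/m.$$
The deletions therefore lower the potential by at least $\omega(D)=M(X)$, and the whole step lowers it by more than $\delta$. There are at most $n\Delta/\delta=n^2/\varepsilon$ steps. At the end, $d(F)\le\Phi\le n\Delta$. ∎

A single edge is a small network, so (5) implies
$$M(\{u,v\})\le d(u,v)+\delta. \tag{6}$$

**Cost shares.** We divide $d(F)$ among the terminals, in the style of moat-based cost shares for spanning trees (compare [12]). Fix an ordering of $L$ with $r$ first. For $v\ne r$, define
$$b_v=\int_0^\infty\mathbf 1\bigl[v\text{ is the first vertex of its component of }W^{\le t}\bigr]\,dt.$$
Then
$$b(L\setminus\{r\})=M(L)=d(F). \tag{7}$$
If $r\in X\subseteq L$ and $J$ is a nonempty initial segment of the ordering, then
$$b(X\setminus J)\le M(X)-M(X\cap J). \tag{8}$$
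Indeed, if $v\in X\setminus J$ is first in its component, that component meets $X$ and misses $J$. Distinct such vertices lie in distinct components. Their number is therefore at most $\kappa_t(X)-\kappa_t(X\cap J)$, and integrating gives (8).

## 4. Three inequalities for a local optimum

Let $M$ belong to the network computed in Lemma 5.

**Lemma 6.** Let $r\in X\subseteq L$. Let $T$ be a tree in the metric, rooted at $r$, that contains $X$ and has all its leaves in $X$. Put
$$c=d(T),\qquad R=4c/k+n\delta.$$
For $r\in A\subseteq X$, let $h(A)$ be the total length of the edges of $T$ with no vertex of $A$ below them. Then there is a number $\Lambda\ge0$ such that
$$M(X)\le pc+R, \tag{9}$$
$$M(X)\le c+\Lambda/2+R, \tag{10}$$
and, for all such $A$,
$$M(X)-M(A)\le c-\Lambda+2h(A)+R. \tag{11}$$

The opposite signs of $\Lambda$ in (10) and (11) are the source of the improvement.

*Proof.* The case $X=\{r\}$ is trivial. Otherwise we normalize $T$. We add zero-length edges between copies of a point, and we suppress non-root nodes with one child, adding the two edge lengths. In this way we may assume that:

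- the root has exactly one child;
- every other non-leaf node, called a *branch node*, has exactly two children;
- the leaves correspond bijectively to $X\setminus\{r\}$.

This changes neither $c$ nor any $h(A)$. Every node is located at a point of $V$, and the length $|e|$ of an edge is at least the distance between its ends. Let $Z$ consist of the root and the branch nodes, so that $|Z|=|X|-1\le n$.

**Markings.** A *marking* selects one child edge at every branch node. For a non-root node $z$, let $\ell(z)$ be the leaf reached from $z$ by following marked edges downward. If $z$ is a leaf, then $\ell(z)=z$.

For a branch node $z$ with children $z',z''$, let $w_z=\ell(z')\ell(z'')$. For the root, with child $z'$, let $w_r=r\,\ell(z')$. Let $P_z$ be the path in $T$ between the ends of $w_z$.

By induction from the leaves, the pairs $w_z$ inside any subtree form a spanning tree on its leaves. Hence $\{w_z:z\in Z\}$ is a spanning tree on $X$. If $z'\in Z$ is a child of $z$, then $w_z$ and $w_{z'}$ share the end $\ell(z')$.

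Let $m_e$ be the number of paths $P_z$ containing the edge $e$. Walk upward, starting with $e$ itself, and suppose that exactly $j\ge0$ marked edges occur before the first unmarked edge. Then $e\in P_z$ precisely when $z$ is the upper end of $e$ or one of its next $j$ ancestors. Thus $m_e=j+1$, and these $m_e$ nodes are consecutive on a path toward the root.

**Blocks.** Choose $o\in\{0,\dots,k-1\}$ uniformly at random. In the tree induced on $Z$, delete each edge whose lower end has depth congruent to $o$ modulo $k$. Call the resulting components *blocks*. A block has at most $k$ levels, hence at most $2^k-1$ nodes.

For a block $B$, the pairs $w_z$ with $z\in B$ form a tree on a set $X_B\subseteq X$ of size $|B|+1$. The union of the paths $P_z$ with $z\in B$ consists of

- the child edges of the nodes of $B$, and
- for each child $z'\notin B$ of a node of $B$, the marked path from $z'$ to $\ell(z')$.

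These pieces are edge-disjoint. All edges of one path of the second kind lie on the same paths $P_z$ with $z\in B$, so we shortcut each such nonempty path to one edge. Give every edge the witnesses $w_z$, $z\in B$, whose paths use it.

The result is a network on $X_B$ with at most $4|B|$ edges, so it is small. Its potential is at most $\sum_e|e|H(m_{e,B})$, where $m_{e,B}=|\{z\in B:e\in P_z\}|$.

In top-down order, each set $X_B$ after the first meets an earlier one, and together these sets cover $X$. By (4) and (5), for every marking and every $o$,
$$M(X)\le\sum_e|e|\sum_BH(m_{e,B})+n\delta. \tag{12}$$

**Proof of (9).** Fix a marking. The $m_e$ nodes whose paths use $e$ lie in more than one block with probability at most $(m_e-1)/k$. In all cases, $\sum_BH(m_{e,B})\le m_e$. Hence
$$\mathbb E_o\sum_BH(m_{e,B})\le H(m_e)+\frac{m_e(m_e-1)}k.$$

Now mark independently and uniformly at every branch node, as in [8]. Then $m_e$ is stochastically dominated by a variable $G$ with $\Pr[G=i]=2^{-i}$ for $i\ge1$. We have
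$$\mathbb E H(G)=\sum_{i\ge1}\frac{2^{1-i}}i=p,\qquad \mathbb E[G(G-1)]=4.$$
Taking expectations in (12) proves (9).

**Proof of (10).** For a branch node $z$, let $a_z\le a'_z$ be the lengths of the shortest downward paths from $z$ to a leaf through its two child edges. Mark the child edge corresponding to $a_z$. Following marked edges from any non-root node then gives a shortest downward path to a leaf.

For the root, put $a_r=0$ and let $a'_r$ be the length of $P_r$. Every path $P_z$ now has length $a_z+a'_z$. Define
$$\Lambda=\sum_{z\in Z}a_z.$$
The downward paths that start with an unmarked edge and then follow marked edges partition the edges of $T$. Therefore
$$\sum_{z\in Z}a'_z=c,\qquad \Lambda\le c,\qquad \sum_e|e|\,m_e=c+\Lambda. \tag{13}$$

We have $H(m)\le(m+1)/2$ for $m\ge1$. The expected number of blocks with $m_{e,B}>0$ is $1+(m_e-1)/k$. Averaging (12) over $o$ gives
$$M(X)\le\sum_e\frac{|e|}2\Bigl(m_e+1+\frac{m_e-1}k\Bigr)+n\delta=c+\frac\Lambda2+\frac\Lambda{2k}+n\delta,$$
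which implies (10).

**Proof of (11).** Keep the marking used for (10). Call an edge *free* if no vertex of $A$ lies below it. The free edges have total length $h(A)$. Call $z\in Z$ *light* if it has a free child edge.

We claim that the pairs $w_z$ with $z$ light connect every vertex of $X$ to $A$.

- In a subtree without vertices of $A$, all branch nodes are light. Their pairs connect all leaves of the subtree to one another.
- In a subtree with a vertex of $A$, every leaf is connected to $A$, by induction. Indeed, if one child subtree of its top node $z$ misses $A$, then $z$ is light, and $w_z$ joins that child subtree to a leaf of the other.
- If $A=\{r\}$, the root is light and $w_r$ supplies the final connection.

This proves the claim. Starting from $A$, add these pairs one at a time, so that each meets the set built so far. By (4), (6) and (13),
$$\begin{aligned}
M(X)-M(A)&\le\sum_{z\text{ light}}(a_z+a'_z)+n\delta\\
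&\le2\sum_{z\text{ light}}a_z+\sum_{z\in Z}(a'_z-a_z)+n\delta\\
&=2\sum_{z\text{ light}}a_z+c-\Lambda+n\delta.
\end{aligned}$$

It remains to show that $\sum_{z\text{ light}}a_z\le h(A)$. At every branch node with two free child edges, designate one of them as the *right* edge. For each light branch node $z$, start with its free child edge that is not a right edge, and then follow right edges down to a leaf. This is possible because every edge below a free edge is free.

The path chosen for $z$ has length at least $a_z$ and uses only free edges. These paths are edge-disjoint: from any edge of such a path, we recover its first edge by walking upward to the first edge that is not a right edge. Since $a_r=0$, the bound follows, and so does (11). ∎

## 5. Proof of Theorem 3

**Construction.** There are at most $n+1$ distinct sets $N_\theta$ with $\theta\in[\gamma,1]$. For each, apply Lemma 5 to $L=N_\theta\cup\{r\}$. Let $F_\theta$ be the resulting edge multiset, and let $T_\theta\subseteq F_\theta$ be a tree containing $L$.

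Order $L$ with $r$ first and the clients by nonincreasing $y$. Let $b^\theta$ be the corresponding shares. Define
$$\xi_v=\frac1{y_v}\int_\gamma^{y_v}b_v^\theta\,d\theta\quad\text{if }y_v\ge\gamma,\qquad \xi_v=0\quad\text{otherwise}.$$
The integrands are piecewise constant, so $\xi$ is rational and computable in polynomial time. By (7), $0\le b_v^\theta\le n\Delta$, and hence $0\le\xi_v\le n\Delta$. Also by (7),
$$\xi\cdot y=\int_\gamma^1d(F_\theta)\,d\theta,$$
which proves (1).

**One threshold.** To prove (2), fix $U\subseteq N$ and an optimal tree $T^*$ for $U\cup\{r\}$, rooted at $r$. For an edge $e$ of $T^*$, let $\eta_e$ be the largest $y_v$ over the vertices $v\in U$ below $e$. If there are none, let $\eta_e=0$.

Fix $\theta\in[\gamma,1]$. Apply Lemma 6 to $X=\{r\}\cup(U\cap N_\theta)$ and to the subtree of $T^*$ formed by the edges with $\eta_e\ge\theta$. Here
$$c=\sum_{e:\,\eta_e\ge\theta}d(e),\qquad R\le\varepsilon\bigl(\operatorname{St}(U)+\Delta\bigr).$$

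For $s\in[\theta,1]$, the set $J=\{r\}\cup N_s$ is an initial segment of the ordering. For $A=X\cap J$, we have $h(A)=\sum_{e:\,\theta\le\eta_e<s}d(e)$. Thus (8) and (11) give
$$\sum_{v\in U:\ \theta\le y_v<s}b_v^\theta\le c-\Lambda+R+2\sum_{e:\,\theta\le\eta_e<s}d(e). \tag{14}$$
Taking $J=\{r\}$ in (8) gives $b^\theta(U\cap N_\theta)\le M(X)$.

Put $\alpha=1/\theta-1=\int_\theta^1s^{-2}\,ds$. For every $x\in[\theta,1]$,
$$\frac1x=1+\int_\theta^1\mathbf 1[x<s]\,\frac{ds}{s^2}.$$
Integrate (14) against $ds/s^2$ and add the bound on $b^\theta(U\cap N_\theta)$. This yields
$$\sum_{v\in U\cap N_\theta}\frac{b_v^\theta}{y_v}\le M(X)+\alpha(c-\Lambda)+\alpha R+2\sum_{e:\,\eta_e\ge\theta}d(e)\Bigl(\frac1{\eta_e}-1\Bigr). \tag{15}$$

We now eliminate $\Lambda$. If $\alpha\ge1/2$, then (10) gives
$$M(X)+\alpha(c-\Lambda)\le(1+\alpha)c+R.$$
If $\alpha\le1/2$, combine (9) and (10) with weights $1-2\alpha$ and $2\alpha$. The terms in $\Lambda$ cancel, leaving
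$$M(X)+\alpha(c-\Lambda)\le\bigl(p+(3-2p)\alpha\bigr)c+R.$$

Accordingly, define
$$K(\theta)=\begin{cases}1/\theta,&\theta\le2/3,\\ p+(3-2p)(1/\theta-1),&\theta\ge2/3.\end{cases}$$
This function is continuous, and $K\ge p$ because $p<3/2$. Inequality (15) becomes
$$\sum_{v\in U\cap N_\theta}\frac{b_v^\theta}{y_v}\le\sum_{e:\,\eta_e\ge\theta}d(e)\Bigl[K(\theta)+2\Bigl(\frac1{\eta_e}-1\Bigr)\Bigr]+\frac{\varepsilon(\operatorname{St}(U)+\Delta)}\theta. \tag{16}$$

**All thresholds.** Integrate (16) over $\theta\in[\gamma,1]$. The left side integrates to $\xi(U)$. Since $\ln(1/\gamma)<1$, we obtain
$$\xi(U)\le\sum_{e:\,\eta_e\ge\gamma}d(e)\,Q(\eta_e)+\varepsilon\bigl(\operatorname{St}(U)+\Delta\bigr), \tag{17}$$
where
$$Q(\eta)=\int_\gamma^\eta K(\theta)\,d\theta+2\Bigl(\frac1\eta-1\Bigr)(\eta-\gamma).$$

The function $Q$ is increasing on $[\gamma,1]$, because $p>1.38$ and $\gamma>0.39$ give
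$$Q'(\eta)=K(\eta)-2+\frac{2\gamma}{\eta^2}\ge p-2+2\gamma>0.$$
Finally, using $\ln\gamma^*=p-2+(2-2p)\ln\frac32$,
$$\begin{aligned}
Q(1)&=\ln\frac2{3\gamma}+\frac p3+(3-2p)\Bigl(\ln\frac32-\frac13\Bigr)\\
&=\ln\frac1\gamma+p-1+(2-2p)\ln\frac32\\
&=1+\ln\frac{\gamma^*}\gamma\ \le\ 1.
\end{aligned}$$
So the sum in (17) is at most $d(T^*)=\operatorname{St}(U)$. This proves (2), and completes the proofs of Theorems 3 and 1. ∎

## 6. Multistage prize-collecting TSP

In this problem each stage has a metric $d^t$. We choose a tour through $r$ and the served vertices of that stage. Penalties and transition costs are as before. The two-threshold rounding of [4] gives ratio 3.034. A single random threshold shared by all stages does better.

We use the following fact from [5], which rests on the Christofides analysis of Wolsey [18] and Shmoys and Williamson [16]. Write $\partial S$ for the set of edges leaving $S$. If $x\ge0$ satisfies $x(\partial S)\ge2$ for every set $S$ that separates two vertices of $Y$, then the Christofides–Serdyukov tour on $Y$ has length at most $\frac32\,d\cdot x$.

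**Proposition 7.** Multistage prize-collecting TSP has a deterministic polynomial-time approximation algorithm with ratio $1/(1-e^{-2/3})<2.056$.

*Proof.* Minimize
$$\sum_t d^t\cdot x^t+\sum_{t,v}\pi_v^t(1-y_v^t)+\sum_{t<\tau,\,v}\lambda_v^t\,|y_v^t-y_v^{t+1}|$$
subject to $x\ge0$, $0\le y\le1$, and $x^t(\partial S)\ge2y_v^t$ whenever $v\in S$ and $r\notin S$. This is a relaxation of the problem. It is solvable in polynomial time as a linear program with minimum-cut separation.

Let $\beta=e^{-2/3}$ and draw one $\theta$ uniformly from $[\beta,1]$. In stage $t$, serve $\{v:y_v^t\ge\theta\}$. Applying the fact above to $x^t/\theta$, the expected tour length is at most
$$\frac{3\ln(1/\beta)}{2(1-\beta)}\,d^t\cdot x^t=\frac{d^t\cdot x^t}{1-\beta}.$$
Vertex $v$ is unserved in stage $t$ with probability at most $(1-y_v^t)/(1-\beta)$. Its status changes between stages $t$ and $t+1$ with probability at most $|y_v^t-y_v^{t+1}|/(1-\beta)$.

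The expected total cost is therefore at most $1/(1-\beta)$ times the value of the relaxation. Thresholding has at most $\tau|V|+1$ distinct outcomes, so we try them all. ∎
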